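\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{para}
\newtheorem{claim}[equation]{}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\calv{{\mathcal V}}
\newcommand\calw{{\mathcal W}}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\lk}{lk}

\title{Finite Covers and Link Exteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact, orientable, irreducible $3$-manifold bounded by tori. We show that no algorithm decides, from a triangulation of $X$, whether some finite cover of $X$ embeds in $S^3$, or equivalently is the exterior of a link in $S^3$. Likewise, no algorithm decides whether $X$ is universal, in the sense that every closed, orientable $3$-manifold contains a link whose exterior covers $X$. When a cover embedding in $S^3$ exists, its least degree is not bounded by any computable function of the number of tetrahedra. It follows that the existence of a finite cover embedding in $\RR^3$ is undecidable for finite $2$-complexes, although the corresponding problem for graphs and the plane is decidable.
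\end{abstract}

\maketitle

\section{Introduction}

Thurston \cite{thurston} discovered that there is a single link in $S^3$ over which every closed, orientable $3$-manifold is a branched cover, and he called such links universal. Hilden, Lozano and Montesinos then showed that the Borromean rings, all hyperbolic two-bridge links, and certain satellite knots are universal, while iterated torus links are not \cite{hlm-borromean}, \cite{hlm-knots}, \cite{hlm-nonsimple}. No description of the class of universal links has been found. Thurston also considered links in other closed manifolds, for which the question becomes one about unbranched covers of the complement; see the account in \cite[Section 3]{ggrr}. The purpose of this paper is to show that in this generality there can be no effective description.

We will say that a compact $3$-manifold $X$ is {\it universal} if every closed, connected, orientable $3$-manifold contains a link whose exterior is a finite cover of $X$. The exterior of a universal link in $S^3$ has this property. A universal manifold must in particular be covered by the exterior of a link in $S^3$, and it is this condition which turns out to be undecidable. Our approach is to compare it with the existence of a periodic tiling of the plane by Wang tiles (see \ref{tiles}). The comparison is made by the following result, which appears below as Theorem \ref{main}.

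\begin{thmA}
There is an algorithm which, given a non-empty finite set $\calw$ of Wang tiles, constructs a triangulated compact, connected, orientable, irreducible $3$-manifold $X$, whose boundary is a non-empty union of incompressible tori, such that the following conditions are equivalent.
\begin{enumerate}
\item $\calw$ admits a periodic tiling of the plane.
\item Some finite cover of $X$ embeds in $S^3$.
\item Some finite cover of $X$ is the exterior of a link in $S^3$.
\item $X$ is universal.
\end{enumerate}
When they hold, the least degree of a cover as in (2) is the least index of a subgroup of $\ZZ^2$ preserving a tiling by $\calw$.
\end{thmA}

Gurevich and Koryakov \cite{gk}, building on work of Berger \cite{berger}, proved that Condition (1) is undecidable. We therefore obtain the next statement, which is Theorem \ref{undecidable}.

\begin{thmB}
For triangulated compact, orientable, irreducible $3$-manifolds $X$ bounded by tori, there is no algorithm to decide whether $X$ has a finite cover that embeds in $S^3$, none to decide whether $X$ is finitely covered by the exterior of a link in $S^3$, and none to decide whether $X$ is universal. Among those $X$ having a finite cover that embeds in $S^3$, the least degree of such a cover is not bounded by any computable function of the number of tetrahedra.
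\end{thmB}

Many of the basic decision problems about compact $3$-manifolds are solvable; see \cite{afw}. In particular, Matou\v sek, Sedgwick, Tancer and Wagner \cite{mstw} gave an algorithm deciding whether a given $3$-manifold, or a given $2$-complex, embeds in $S^3$. Thus the difficulty in Theorem B lies entirely in the passage to a cover. Bridson and Wilton \cite{bw} showed that one cannot decide whether a finite complex has a non-trivial finite cover, but that source of undecidability is not available here, since the fundamental groups of our manifolds are residually finite.

One dimension lower, the passage to a cover causes no such difficulty. The class of graphs having a finite planar cover is closed under taking minors, and hence is recognizable in polynomial time; see \cite{hlineny}. The following result, proved as Theorem \ref{complexes}, shows that this has no analogue for $2$-complexes.

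\begin{thmC}
There is no algorithm to decide whether a finite, connected $2$-dimensional simplicial complex has a finite cover that embeds piecewise linearly in $\RR^3$.
\end{thmC}

We should say plainly what is not proved here. Our manifolds contain essential tori, and in general they do not themselves lie in $S^3$. We therefore obtain no undecidability result for hyperbolic manifolds, or for the narrower problem of branched covers over a link in $S^3$. Nor do we determine whether every hyperbolic link in $S^3$ is universal, or answer the related question of Sakuma about hyperbolic orbifolds recorded in \cite{hlm-orbifolds}.

The closest earlier work is that of de Mesmay, Rieck, Sedgwick and Tancer \cite{mrst}, who proved that embeddability in $S^3$ is NP-hard. We take from them the idea of letting Dehn filling slopes represent the truth values of a Boolean formula. We apply it to a formula repeated periodically over $\ZZ^2$; formulas with a group of symmetries were studied by Freedman \cite{freedman}. The formula is encoded by a family of genus one knots in a connected sum of simple pieces, and a solution corresponds to an embedding of an abelian cover in which the lifts of these knots are trivial. The knots are of the commutator type familiar from clasper theory \cite{habiro}. To force their lifts to be trivial we replace their neighborhoods by knot exteriors. This is the operation known as infection \cite{cot}, and it is undone by the re-embedding argument of Fox \cite{fox}.

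The main obstacle is that the resulting manifold has a great many finite covers which bear no evident relation to the formula, and any one of them might embed in $S^3$. We overcome this by doubling the manifold along one boundary torus. If a cover of the double lies in $S^3$, then the lifted tori all separate, and so the pieces into which they cut the cover are arranged in a tree. The doubling, together with Reid's theorem on arithmetic knots \cite{reid}, ensures that a suitable outermost piece comes from one of the abelian covers that we understand.

Section \ref{prelim} contains conventions and the reduction from tiles to formulas. Sections \ref{tori} and \ref{barbells} supply the facts that we need about tori and genus one knots in $S^3$. The manifold is built in Section \ref{construction}. In Section \ref{embedding} we pass from a solution to an embedded cover, and in Section \ref{recovering}, where the tree argument is given, we go back. Theorems A, B and C are deduced in Section \ref{conclusion}.

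\section{Conventions and Background}\label{prelim}

\begin{para}
We work in the PL category. Manifolds are orientable, and covers of connected spaces are understood to be connected and unbranched unless we say otherwise. The {\it exterior} of a link is the complement of the interior of a regular neighborhood. We use Alexander's theorems \cite{alexander} that a sphere in $S^3$ bounds a ball on each side, and that a torus in $S^3$ bounds a solid torus on at least one side. Other standard facts about $3$-manifolds may be found in \cite{hempel}.
\end{para}

\begin{para}
We set $\TT=\RR^2/\ZZ^2$. A {\it slope} on a torus is an isotopy class of unoriented essential simple closed curves; on $\TT$ it is specified by a primitive vector of $\ZZ^2$. The {\it distance} between two slopes is the absolute value of their intersection number. If the two boundary components of $\TT\times[0,1]$ are filled along slopes at distance $1$, the result is $S^3$. The {\it framing number} of a framed knot in $S^3$ is its linking number with the parallel copy given by the framing.
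\end{para}

\begin{para}\label{tree}
Let $Z\subset S^3$ be a compact, connected $3$-manifold, and suppose that finitely many disjoint, closed, connected surfaces are given in $\inter Z$. The {\it dual graph} has a vertex for each piece into which the surfaces cut $Z$, and an edge for each surface. Since each surface separates $S^3$, each edge separates the dual graph. Hence the dual graph is a tree. In particular, two pieces share at most one of the surfaces.
\end{para}

\begin{para}\label{tiles}
A {\it Wang tile} is a unit square with colored sides. A {\it tiling} by a finite set $\calw$ of Wang tiles is a map $\ZZ^2\to\calw$ under which adjacent tiles give the same color to their common side. It is {\it periodic} if it is invariant under a finite-index subgroup of $\ZZ^2$. According to \cite{gk}, no algorithm decides whether a given $\calw$ admits a periodic tiling.
\end{para}

\begin{definition}\label{formula}
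Let $\calv$ be a non-empty finite set, whose elements will be called {\it variables}. A {\it literal} is a triple $(v,\varepsilon,g)\in\calv\times\{0,1\}\times\ZZ^2$. Given a function $f:\ZZ^2\times\calv\to\{0,1\}$, we say that this literal is {\it true at} $x\in\ZZ^2$ if $f(x+g,v)=\varepsilon$. A {\it clause} is an ordered triple of literals, not necessarily distinct, and a {\it formula} $\Phi$ is a finite set of clauses. We call $f$ a {\it solution} of $\Phi$ if for every $x\in\ZZ^2$, each clause of $\Phi$ has a literal which is true at $x$.
\end{definition}

\begin{lemma}\label{tiles to formula}
From a non-empty finite set $\calw$ of Wang tiles one can compute a formula $\Phi$ such that, for every subgroup $\Lambda$ of $\ZZ^2$, there is a $\Lambda$-invariant tiling by $\calw$ if and only if $\Phi$ has a $\Lambda$-invariant solution.
\end{lemma}

\begin{proof}
At first we allow clauses of any positive length. Take the tiles as variables, and include the clause consisting of all the literals $(\tau,1,0)$ with $\tau\in\calw$. For $g\in\{(1,0),(0,1)\}$, include the clause $((\tau,0,0),(\tau',0,g))$ whenever the tile $\tau'$ at position $g$ fails to match the tile $\tau$ at position $0$. The indicator function of a tiling is a solution. Conversely, if we order $\calw$, a solution $f$ gives a tiling by assigning to $x$ the first $\tau$ with $f(x,\tau)=1$. Both constructions preserve $\Lambda$-invariance.

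A clause of length less than $3$ may be lengthened by repeating a literal. A clause $(\ell_1,\ldots,\ell_k)$ with $k>3$ may be replaced by the two shorter clauses
$$(\ell_1,\ell_2,(w,1,0))\quad\text{and}\quad((w,0,0),\ell_3,\ldots,\ell_k),$$
where $w$ is a new variable. A solution of the new system solves the old one. A $\Lambda$-invariant solution of the old system extends to one of the new system if we set $f(x,w)=1$ exactly when one of $\ell_3,\ldots,\ell_k$ is true at $x$. Finitely many such replacements produce $\Phi$.
\end{proof}

\section{Tori in the $3$-sphere}\label{tori}

\begin{para}\label{basis}
Let $T\subset S^3$ be a torus, and let $W_-$ and $W_+$ be the closures of its complementary components. By Alexander duality, $H_1(W_-)$ and $H_1(W_+)$ are infinite cyclic and are dually paired by the linking number. The Mayer--Vietoris sequence gives an isomorphism $H_1(T)\to H_1(W_-)\oplus H_1(W_+)$. Hence there is a basis $\lambda_-,\lambda_+$ of $H_1(T)$ such that $\lambda_\pm$ generates the kernel of $H_1(T)\to H_1(W_\pm)$. We call the slope of $\lambda_\pm$ the {\it longitude} of $W_\pm$.
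\end{para}

\begin{lemma}\label{two slopes}
On a torus $T\subset S^3$ there are exactly two slopes whose curves, framed by $T$, have framing number $0$. The distance between them is $1$.
\end{lemma}

\begin{proof}
The framing number of a curve on $T$ is the linking number of its push-offs into $W_-$ and $W_+$. For a curve in the class $p\lambda_-+q\lambda_+$, these push-offs represent $q$ and $p$ times generators of $H_1(W_-)$ and $H_1(W_+)$ respectively. The framing number is therefore $\pm pq$.
\end{proof}

The next lemma is the case of Fox's re-embedding argument \cite{fox} in which all the surfaces are tori.

\begin{lemma}\label{reembed}
Let $E_1,\ldots,E_r$ be disjoint compact, connected $3$-dimensional submanifolds of $S^3$, each bounded by one torus. Let $\Sigma$ be obtained from $S^3$ by replacing each $E_i$ by a solid torus $J_i$ whose meridian is the longitude of $E_i$. Then $\Sigma$ is a $3$-sphere. For each $i$ such that $E_i$ is not a solid torus, the core of $J_i$ is unknotted in $\Sigma$.
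\end{lemma}

\begin{proof}
Suppose first that $r=1$. If $E_1$ is a solid torus, the replacement changes nothing. Otherwise $W=\overline{S^3-E_1}$ is a solid torus, and by \ref{basis} its meridian is at distance $1$ from the longitude of $E_1$. Thus $W\cup J_1$ is a genus one Heegaard splitting of the $3$-sphere, and the core of $J_1$ is unknotted.

In general we make the replacements one at a time. Each step produces a $3$-sphere containing those $E_i$ which have not yet been replaced. The final result does not depend on the order of the steps, and so we may treat any given $E_i$ last. This gives both assertions.
\end{proof}

\begin{corollary}\label{link exterior}
Let $Z\subset S^3$ be a compact, connected $3$-manifold whose boundary consists of $r\ge1$ tori. Then $Z$ is homeomorphic to the exterior of an $r$-component link in $S^3$.
\end{corollary}

\begin{proof}
By \ref{tree}, applied to the components of $\partial Z$ in $S^3$, each component of $\overline{S^3-Z}$ is bounded by one torus. Apply Lemma \ref{reembed} to these components.
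\end{proof}

\begin{para}\label{eight}
Throughout the paper, $E$ will denote the exterior of the figure-eight knot. Its interior is an arithmetic hyperbolic manifold \cite{riley}. Reid's theorem \cite{reid} asserts that the figure-eight is the only knot in $S^3$ whose complement is arithmetic.
\end{para}

\begin{lemma}\label{rigid}
If a finite cover $E'$ of $E$ has connected boundary and embeds in $S^3$, then it has degree $1$.
\end{lemma}

\begin{proof}
By Corollary \ref{link exterior}, $E'$ is a knot exterior. Its interior is arithmetic, since it covers $\inter E$. Hence $E'$ is homeomorphic to $E$ by Reid's theorem. By Mostow--Prasad rigidity the two have the same hyperbolic volume, and so the degree is $1$.
\end{proof}

\begin{para}\label{infection}
Let $\eta$ be a framed knot in the interior of a $3$-manifold. To {\it infect along} $\eta$ is to remove the interior of a regular neighborhood of $\eta$ and to glue in a copy of $E$. The gluing takes the longitude of $E$ to the meridian of $\eta$, and the meridian of the figure-eight knot to the framing curve of $\eta$.

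Suppose that $\eta$ is an unknot with framing number $0$ in the interior of a ball $B\subset S^3$. The exterior of $\eta$ in $S^3$ is a solid torus whose meridian is the framing curve, so infection turns $S^3$ into a $3$-sphere. It therefore turns $B$ into a ball. Consequently, suppose that $L\cup\eta_1\cup\cdots\cup\eta_r$ is the split union of a link $L$ and a trivial link whose components have framing number $0$. Then infection along all the $\eta_i$ yields a $3$-sphere in which $L$ has its original link type.
\end{para}

\section{Barbells and their knots}\label{barbells}

\begin{definition}\label{barbell}
A {\it barbell} in a $3$-manifold $Y$ is a graph $\Theta=u\cup\gamma\cup u'\subset\inter Y$, where $u$ and $u'$ are disjoint framed simple closed curves, and $\gamma$ is an arc joining $u$ to $u'$ and otherwise disjoint from them. We call $u$ and $u'$ the {\it loops} of $\Theta$, and $\gamma$ its {\it bar}.

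Let $H$ be a regular neighborhood of $\Theta$. A disk $\Delta$ dual to the bar cuts $H$ into solid tori $U$ and $U'$ with cores $u$ and $u'$. Choose curves $a\subset\partial U$ and $a'\subset\partial U'$ representing the framings of $u$ and $u'$, such that each meets $\Delta$ in one arc and these two arcs cross once. Let $A\subset\partial U$ and $A'\subset\partial U'$ be thin annular neighborhoods of $a$ and $a'$, meeting in a square in $\inter\Delta$. Then $S=A\cup A'$ is a compact orientable surface of genus one with connected boundary. We call $\eta=\partial S$ the {\it knot of} $\Theta$, and we give it the framing determined by $S$.

When several disjoint barbells are considered, their neighborhoods $H$ are taken to be disjoint.
\end{definition}

\begin{para}\label{commutator}
Note that $\eta$ is freely homotopic in $H$ to the commutator of the two loops, suitably oriented and joined by the bar. Note also that if $Y\subset S^3$, then $\eta$ has framing number $0$, because $S$ is a Seifert surface for it.
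\end{para}

\begin{lemma}\label{knotted}
Let $\Theta$ be a barbell in $S^3$ whose loops have linking number $0$. If the knot of $\Theta$ is unknotted, then at least one of the loops has framing number $0$.
\end{lemma}

\begin{proof}
We use the notation of Definition \ref{barbell}. Let $p$ and $p'$ be the framing numbers of $u$ and $u'$. Orient $S$ so that its positive normal along $a$ points into $U$, and let $\theta$ denote its Seifert form. The positive push-off $a^+$ is homologous in $\inter U$ to the core $u$, while $a'$ is homologous in $U'$ to $u'$. Hence
$$\theta(a,a')=\lk(a^+,a')=\pm\lk(u,u')=0.$$
We also have $\theta(a,a)=p$ and $\theta(a',a')=p'$. Thus the Seifert matrix $V$ is triangular, and $\det V=pp'$. In the Alexander polynomial $\det(V-tV^T)$, both the constant term and the coefficient of $t^2$ are equal to $\det V$. For an unknot this polynomial is a monomial, and so $pp'=0$.
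\end{proof}

\begin{lemma}\label{unlinked}
Let $\Theta_1,\ldots,\Theta_r$ be disjoint barbells in $S^3$, with knots $\eta_1,\ldots,\eta_r$, and let $L$ be a link disjoint from their regular neighborhoods. Suppose that for each $i$, some loop $u_i$ of $\Theta_i$ has framing number $0$ and bounds a disk $D_i$ with
$$D_i\cap(L\cup\Theta_i\cup\Theta_{i+1}\cup\cdots\cup\Theta_r)=u_i.$$
Then $L\cup\eta_1\cup\cdots\cup\eta_r$ is the split union of $L$ and a trivial link.
\end{lemma}

\begin{proof}
It suffices to show that each $\eta_i$ bounds a disk disjoint from $L\cup\eta_{i+1}\cup\cdots\cup\eta_r$; the conclusion then follows by downward induction on $i$.

Fix $i$. Let $H_j$ denote the regular neighborhood of $\Theta_j$, and use the notation of Definition \ref{barbell} for $\Theta_i$, with $u=u_i$. We may shrink $H_i,\ldots,H_r$ by an ambient isotopy fixing $L\cup\Theta_i\cup\cdots\cup\Theta_r$. We may therefore assume that $D_i$ misses $H_j$ for $j>i$, and that it meets $H_i$ in an annulus joining $u$ to a curve $a_0\subset\partial U-\Delta$. Since $u$ has framing number $0$, the curves $a_0$ and $a$ have the same slope on $\partial U$. Isotopy classes of non-separating curves in a once-punctured torus are determined by their slopes, so after an isotopy of $D_i$ near $H_i$ we may assume that $a_0$ is disjoint from $A\cup\Delta$.

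Now $a$ and $a_0$ cobound a properly embedded annulus in $U$. The union of this annulus with $\overline{D_i-U}$ is a disk which meets $S$ precisely in its boundary $a$. Compressing $S$ along this disk turns it into a disk bounded by $\eta_i$. The latter lies in a small neighborhood of $H_i\cup D_i$, and is therefore disjoint from $L$ and from $\eta_j$ for $j>i$.
\end{proof}

\section{The manifold associated with a formula}\label{construction}

In this section and the next two, we fix a formula $\Phi$ with variable set $\calv$.

\begin{para}\label{blocks}
For each variable $v$ and each clause $c$, let $B_v$ and $B_c$ be copies of $\TT\times[0,1]$. Let $L_*\subset S^3$ be the link consisting of the Borromean rings together with a small meridian circle $o$ of one of the rings, and let $B_*$ be its exterior. We refer to the manifolds $B_i$, for $i\in I:=\calv\sqcup\Phi\sqcup\{*\}$, as {\it blocks}. Let $Q$ be one further copy of $\TT\times[0,1]$, and let $T$ denote its boundary component $\TT\times\{0\}$.

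Choose a ball $\beta\subset\inter Q$, and disjoint balls $\beta_i\subset\inter\beta$ for $i\in I$. Let $Q^\circ$ be obtained from $Q$ by removing the interiors of the $\beta_i$. Let $B_i^\circ$ be obtained from $B_i$ by removing the interior of a ball, whose position will be specified below. Gluing the sphere boundary component of each $B_i^\circ$ to $\partial\beta_i$, we obtain the connected sum
$$Y=Q^\circ\cup\bigcup_{i\in I}B_i^\circ .$$
It is the exterior of a split link in $S^3$.

With a base point in $\beta\cap Q^\circ$, we have $\pi_1(Q^\circ)=\ZZ^2$, and $\pi_1(Y)$ is the free product of $\ZZ^2$ and the groups $G_i=\pi_1(B_i)$. A path in $Q^\circ$ with endpoints in $\beta$ determines an element of $\pi_1(Q,\beta)=\ZZ^2$, which we call its {\it displacement}.
\end{para}

\begin{para}\label{main barbells}
We next choose a family of disjoint barbells in $Y$. The bar of each will leave a block, cross $Q^\circ$, and enter a second block, meeting each of the two corresponding spheres once. Set
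$$s_1=(1,0),\quad s_2=(0,1),\quad s_3=(1,1),\qquad r_0=(1,1),\quad r_1=(1,-1).$$
Any two of the slopes $s_j$ are at distance $1$, whereas $r_0$ and $r_1$ are at distance $2$.

Let $c$ be a clause, let $j\in\{1,2,3\}$, and let $(v,\varepsilon,g)$ be the $j$th literal of $c$. There is to be a barbell $\Theta_{c,j}$ having one loop of slope $s_j$ in a level torus of $B_c$, and one loop of slope $r_\varepsilon$ in a level torus of $B_v$. Each loop is framed by its level torus. The bar, traversed from $B_c$ to $B_v$, crosses $Q^\circ$ with displacement $g$. Inside the blocks we arrange matters as follows.

\begin{enumerate}[(i)]
\item In $B_v$, the loops of slope $r_0$ are disjoint curves in $\TT\times\{1/4\}$, and those of slope $r_1$ are disjoint curves in $\TT\times\{3/4\}$. The removed ball, and the bars apart from their endpoints, lie in $\TT\times(1/4,3/4)$.
\item In $B_c$, the loop of $\Theta_{c,j}$ is $\ell_j\times\{j/4\}$, where $\ell_1,\ell_2,\ell_3$ are closed geodesics in $\TT$ of slopes $s_1,s_2,s_3$ with no common point. These geodesics cut out a triangle $\delta$ having one side on each of them. The removed ball, and the bars apart from their endpoints, lie in $(\inter\delta)\times(0,1)$.
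\end{enumerate}
\end{para}

\begin{para}\label{auxiliary}
We add some {\it auxiliary} barbells, whose only purpose is to make the final manifold irreducible. There is one for each $i\in I-\{*\}$ and each $g\in\{(0,0),(1,0)\}$. One of its loops is a meridian of $o$ in $B_*$, with framing number $0$ in the $3$-sphere containing $L_*$. The other is a homotopically non-trivial curve in $B_i^\circ$, with any framing. Its bar, traversed from $B_*$ to $B_i$, crosses $Q^\circ$ with displacement $g$. We take the meridians of $o$ to lie on the inner boundary of a collar of the corresponding component of $\partial B_*$. This collar is to miss the removed ball and to meet the bars only in their endpoints. Subject to these conditions, and to the disjointness of all the barbells, the choices are arbitrary.
\end{para}

\begin{para}\label{X}
Let $\eta\subset Y$ denote the union of the knots of all these barbells, and let $C$ denote its exterior in $Y$. Let $X_1$ be the manifold obtained from $Y$ by infecting along every component of $\eta$. Thus $X_1$ is the union of $C$ with a number of copies of $E$. Finally, we define
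$$X=X(\Phi)=X_1\cup_T\overline X_1$$
to be the double of $X_1$ along the single boundary component $T$. A bar over a symbol will indicate the corresponding object in the second half. The manifold $X$ is compact, connected and orientable, and $\partial X$ is a non-empty union of tori. Every step of the construction can be carried out with explicit polygons and subdivisions, so that a triangulation of $X$ can be computed from $\Phi$.
\end{para}

\begin{proposition}\label{irreducible}
The manifold $X$ is irreducible, and its boundary is incompressible.
\end{proposition}

\begin{proof}
We first show that $C$ is irreducible. Let $\Sigma$ be a sphere in $\inter C$, and consider the action of $\pi_1(Y)$ on the tree dual to the preimage of $\Sigma$ in the universal cover of $Y$. The edge stabilizers are trivial, so a non-trivial element fixes at most one vertex. Each component of $\eta$ is disjoint from $\Sigma$, and so represents elements which fix a vertex.

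The groups $\ZZ^2$ and $G_i$ are non-cyclic and freely indecomposable. For $G_*$ this holds because $L_*$ is a non-split link with more than one component. Hence each of these groups fixes a unique vertex. Denote these vertices by $w_Q$ and $w_i$.

Suppose that $a$ and $b$ are non-trivial elements fixing distinct vertices $w$ and $w'$. Then $a$ and $ba^{-1}b^{-1}$ fix the distinct vertices $w$ and $bw$, so that their product $[a,b]$ fixes no vertex \cite[I.6.5]{serre}. Now by \ref{commutator}, the knot of the auxiliary barbell indexed by $i$ and $g$ represents $[a,gbg^{-1}]$ for some non-trivial $a\in G_*$ and $b\in G_i$. It follows that $w_*=gw_i$. Taking $g=(0,0)$, we find that all the $w_i$ are equal to $w_*$. Taking $g=(1,0)$, we find that a non-trivial element of $\ZZ^2$ fixes $w_*$, whence $w_Q=w_*$. Thus $\pi_1(Y)$ fixes a vertex.

This means that $\Sigma$ separates $Y$, and that one side is simply connected. That side contains no boundary torus, and since $Y$ embeds in $S^3$ it is a ball. Each component of $\eta$ represents the commutator of non-trivial elements lying in conjugates of distinct free factors, and is therefore homotopically non-trivial in $Y$. Hence the ball contains no component of $\eta$, and it lies in $C$.

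So $C$ is irreducible. As $\partial C$ is a disconnected union of tori, it is incompressible. The manifold $E$ is also irreducible with incompressible boundary. Since $X$ is obtained by gluing copies of $C$ and $E$ along boundary components, it has the same properties.
\end{proof}

\begin{para}\label{covers}
Let $\Lambda$ be a finite-index subgroup of $\ZZ^2$. We denote by $Y_\Lambda$ the cover of $Y$ corresponding to the preimage of $\Lambda$ under the retraction $\pi_1(Y)\to\ZZ^2$ which kills the $G_i$. It is the connected sum of $Q_\Lambda=(\RR^2/\Lambda)\times[0,1]$ with blocks $B_{x,i}$, where $x\in\ZZ^2/\Lambda$ and $i\in I$. Each punctured block $B_{x,i}^\circ$ maps homeomorphically onto $B_i^\circ$.

The regular neighborhood of each barbell lifts homeomorphically to $Y_\Lambda$. If $(v,\varepsilon,g)$ is the $j$th literal of $c$, then $\Theta_{c,j}$ has one lift $\Theta_{x,c,j}$ for each $x$, and its loops lie in $B_{x,c}$ and $B_{x+g,v}$. The knots of the lifted barbells, with their framings, are the components of the preimage of $\eta$.

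The torus $T$ has connected preimage in $Y_\Lambda$. Let $DY_\Lambda$ denote the double of $Y_\Lambda$ along this preimage. Infecting $DY_\Lambda$ along the knots of all the barbells in both halves, we obtain a cover $X_\Lambda$ of $X$, of degree $[\ZZ^2:\Lambda]$.
\end{para}

\section{From a solution to an embedding}\label{embedding}

\begin{proposition}\label{forward}
Let $\Lambda$ be a finite-index subgroup of $\ZZ^2$, and suppose that $\Phi$ has a $\Lambda$-invariant solution. Then $X_\Lambda$ is the exterior of a link in $S^3$ which has the Borromean rings as a sublink.
\end{proposition}

\begin{proof}
We regard the solution as a function $f$ on $(\ZZ^2/\Lambda)\times\calv$. The manifold $DY_\Lambda$ is the connected sum of $Q_\Lambda\cup\overline Q_\Lambda$, which is the product of a torus with an interval, and the blocks in the two halves. We will fill the boundary of each summand so as to obtain $S^3$. For $Q_\Lambda\cup\overline Q_\Lambda$ we use any two slopes at distance $1$. The blocks in the first half are filled as follows, and those in the second half are filled symmetrically.
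\begin{enumerate}[(a)]
\item Each block $B_{x,*}$ is filled along the meridians of $L_*$.
\item Consider a block $B_{x,v}$. If $f(x,v)=0$, we fill $\TT\times\{0\}$ along $r_0$, and $\TT\times\{1\}$ along $(1,0)$. If $f(x,v)=1$, we fill $\TT\times\{1\}$ along $r_1$, and $\TT\times\{0\}$ along $(1,0)$.
\item Consider a block $B_{x,c}$. Choose an index $j$ such that the $j$th literal of $c$ is true at $x$, and let $k<l$ be the other two indices. We fill $\TT\times\{0\}$ along $s_k$, and $\TT\times\{1\}$ along $s_l$.
\end{enumerate}
Each summand becomes a $3$-sphere. Thus $DY_\Lambda$ is identified with the exterior of the link in $S^3$ formed by the cores of the filling solid tori. Let $L$ be the copy of the Borromean rings formed by three of the cores in one of the blocks $B_{x,*}$. We claim:

\begin{claim}\label{ordering}
The barbells in $DY_\Lambda$ can be ordered so that, together with $L$, they satisfy the hypothesis of Lemma \ref{unlinked}.
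\end{claim}

To prove \ref{ordering}, we divide the barbells into three classes, and list the classes in order. Each disk that we use will lie in a single filled block, away from the removed ball. It will be the union of a product annulus, running from a loop to a boundary torus of the block, and a meridian disk of the solid torus attached there. Such a disk is transverse to the torus which frames the loop, and so the loop has framing number $0$. None of the disks will meet $L$.

The first class consists of the lifts of the auxiliary barbells. By \ref{auxiliary} and (a), each of these has a loop bounding a disk which crosses the collar and is otherwise disjoint from all the barbells. This disk meets a core corresponding to $o$, but it misses the Borromean rings.

The second class consists of the barbells $\Theta_{x,c,j}$ for which the $j$th literal $(v,\varepsilon,g)$ of $c$ is true at $x$, together with their counterparts in the second half. Here $f(x+g,v)=\varepsilon$. Consider the loop of slope $r_\varepsilon$ in $B_{x+g,v}$. By (b) it bounds a disk, running downward from level $1/4$ if $\varepsilon=0$ and upward from level $3/4$ if $\varepsilon=1$. By \ref{main barbells}(i), the interior of this disk meets no barbell outside the first class.

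The third class consists of all the remaining barbells. Consider one which has a loop in $B_{x,c}$, and let $j,k,l$ be as in (c). Since $\Theta_{x,c,j}$ belongs to the second class, our barbell is $\Theta_{x,c,k}$ or $\Theta_{x,c,l}$. The loop of $\Theta_{x,c,k}$ bounds a disk running downward from level $k/4$, and that of $\Theta_{x,c,l}$ bounds a disk running upward from level $l/4$. As $k<l$, neither disk meets the other loop. By \ref{main barbells}(ii), the interiors of these disks miss the removed ball and the bars of the three barbells $\Theta_{x,c,1},\Theta_{x,c,2},\Theta_{x,c,3}$. Hence the only barbells that their interiors can meet are $\Theta_{x,c,j}$ and those of the first class. The same holds in the second half. Thus \ref{ordering} is proved, with any ordering inside each class.

By Lemma \ref{unlinked}, the knots of the barbells form a trivial link which is split from $L$. By \ref{commutator} they have framing number $0$. According to \ref{infection}, infection along these knots turns $S^3$ into a $3$-sphere in which $L$ is still a copy of the Borromean rings. The infection takes place in the interior of $DY_\Lambda$, and turns $DY_\Lambda$ into $X_\Lambda$. Hence $X_\Lambda$ is the exterior of a link containing $L$.
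\end{proof}

\begin{corollary}\label{universal}
If $\Phi$ has a solution invariant under a finite-index subgroup of $\ZZ^2$, then $X$ is universal.
\end{corollary}

\begin{proof}
Let $L'\supset L$ be the link given by Proposition \ref{forward}, where $L$ is the Borromean rings. By \cite{hlm-borromean}, every closed, connected, orientable $3$-manifold $M$ admits a finite branched covering $M\to S^3$ with branch set contained in $L$. The preimage of $L'$ is a link in $M$. Its exterior is a finite cover of $X_\Lambda$, and hence of $X$.
\end{proof}

\section{From an embedding to a solution}\label{recovering}

An arbitrary finite cover of $X$ need not resemble any of the covers $X_\Lambda$. The following lemma shows that if it lies in $S^3$, then a part of it does.

\begin{lemma}\label{outermost}
Suppose that a cover $X'$ of $X$, of finite degree $d$, embeds in $S^3$. Then there exist a subgroup $\Lambda$ of index at most $d$ in $\ZZ^2$, and an embedding of $Y_\Lambda$ in $S^3$ under which every component of the preimage of $\eta$ is unknotted.
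\end{lemma}

\begin{proof}
We regard $X'$ as a submanifold of $S^3$. Cut it along the preimages of $T$ and of all the tori bounding copies of $E$ in the two halves of $X$. By \ref{tree}, the dual graph is a tree. We will call a piece {\it central} if it covers $C$ or $\overline C$; every other piece covers a copy of $E$. A torus lying over $T$ joins two central pieces, and each of the other tori joins a central piece to a non-central one.

There are at least two central pieces. Take one of them as the root of the tree, and let $C'$ be a central piece at the greatest distance from the root. By the symmetry of $X$ we may assume that $C'$ covers $C$. Let $E_1,\ldots,E_r$ be the non-central pieces adjacent to $C'$. We claim:

\begin{claim}\label{leaf}
Exactly one component of $\partial C'$ lies over $T$, and each $E_i$ maps homeomorphically onto a copy of $E$.
\end{claim}

To prove \ref{leaf}, note that some component of $\partial C'$ lies over $T$, and that across any such component there is a central piece. This piece cannot be farther from the root than $C'$, and so it is the parent of $C'$. In a tree only one edge joins a vertex to its parent. This gives the first assertion, and also shows that each $E_i$ is a child of $C'$. Every boundary component of $E_i$ joins it to a central piece. If $E_i$ had a second boundary component, it would therefore have a central child, contrary to the choice of $C'$. Hence $\partial E_i$ is connected, and the second assertion follows from Lemma \ref{rigid}.

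Now apply Lemma \ref{reembed} to $E_1,\ldots,E_r$. We obtain a $3$-sphere containing
$$Y'=C'\cup J_1\cup\cdots\cup J_r,$$
in which the core of each solid torus $J_i$ is unknotted. By \ref{leaf}, each $\partial J_i=\partial E_i$ maps homeomorphically onto the boundary of the regular neighborhood of a component of $\eta$. By \ref{infection}, the meridian of $J_i$, which is the longitude of $E_i$, maps to the meridian of that component. Hence the covering $C'\to C$ extends to an unbranched covering $Y'\to Y$, of degree at most $d$, under which the preimage of $\eta$ is the union of the cores of the $J_i$.

It remains to identify $Y'$. Cut it along the preimages of the spheres $\partial\beta_i$. By \ref{tree}, the dual graph is again a tree. Every piece lying over $Q^\circ$ contains a torus lying over $T$, and so by \ref{leaf} there is only one such piece. It is the cover of $Q^\circ$ corresponding to some subgroup $\Lambda$ of index at most $d$. A piece lying over $B_i^\circ$ can be adjacent only to this piece, and so it has just one sphere boundary component. But the number of its sphere boundary components is equal to its degree over $B_i^\circ$. Hence this degree is $1$, and $Y'$ is the cover $Y_\Lambda$.
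\end{proof}

\begin{proposition}\label{backward}
If a cover of $X$ of finite degree $d$ embeds in $S^3$, then $\Phi$ has a solution invariant under a subgroup of index at most $d$ in $\ZZ^2$.
\end{proposition}

\begin{proof}
Fix $\Lambda$ and an embedding $Y_\Lambda\subset S^3$ as in Lemma \ref{outermost}. Let $i$ be a variable or a clause, and let $x\in\ZZ^2/\Lambda$. The sphere in $\partial B_{x,i}^\circ$ bounds a ball in $S^3$ on the side away from $B_{x,i}^\circ$. Hence the inclusion of $B_{x,i}^\circ$ extends to an embedding of $B_{x,i}=\TT\times[0,1]$ in $S^3$. The framing number of a curve in a level torus, framed by that torus, therefore depends only on its slope $s$. We denote it by $\varphi_{x,i}(s)$. By Lemma \ref{two slopes}, the function $\varphi_{x,i}$ vanishes on exactly two slopes, and these are at distance $1$.

For a variable $v$, it follows that $\varphi_{x,v}$ cannot vanish on both $r_0$ and $r_1$. Thus if we set $f(x,v)=1$ when $\varphi_{x,v}(r_1)=0$, and $f(x,v)=0$ otherwise, we have
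\begin{equation}\label{value}
\varphi_{x,v}(r_\varepsilon)=0\quad\Longrightarrow\quad f(x,v)=\varepsilon
\end{equation}
for $\varepsilon=0,1$. We regard $f$ as a $\Lambda$-invariant function on $\ZZ^2\times\calv$, and we will show that it is a solution.

Let $x$ and a clause $c$ be given. Since $s_1$, $s_2$ and $s_3$ are distinct slopes, there is an index $j$ with $\varphi_{x,c}(s_j)\ne0$. Let $(v,\varepsilon,g)$ be the $j$th literal of $c$. The loops of the barbell $\Theta_{x,c,j}$ have framing numbers $\varphi_{x,c}(s_j)$ and $\varphi_{x+g,v}(r_\varepsilon)$. They lie in different blocks, so that they are separated by a sphere and have linking number $0$. The knot of this barbell is unknotted, and hence Lemma \ref{knotted} gives $\varphi_{x+g,v}(r_\varepsilon)=0$. By (\ref{value}) we have $f(x+g,v)=\varepsilon$, which says that the $j$th literal of $c$ is true at $x$.
\end{proof}

\section{Undecidability}\label{conclusion}

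We can now prove Theorem A of the introduction.

\begin{theorem}\label{main}
There is an algorithm which, given a non-empty finite set $\calw$ of Wang tiles, constructs a triangulated compact, connected, orientable, irreducible $3$-manifold $X$, whose boundary is a non-empty union of incompressible tori, such that the following conditions are equivalent.
\begin{enumerate}
\item $\calw$ admits a periodic tiling of the plane.
\item Some finite cover of $X$ embeds in $S^3$.
\item Some finite cover of $X$ is the exterior of a link in $S^3$.
\item $X$ is universal.
\end{enumerate}
When they hold, the least degree of a cover as in (2) is the least index of a subgroup of $\ZZ^2$ preserving a tiling by $\calw$.
\end{theorem}

\begin{proof}
Let $\Phi$ be the formula given by Lemma \ref{tiles to formula}, and set $X=X(\Phi)$. By \ref{X} and Proposition \ref{irreducible}, $X$ can be computed from $\calw$ and has the stated topological properties. Condition (1) implies (4) by Corollary \ref{universal}. It is immediate from the definitions that (4) implies (3) and that (3) implies (2). Condition (2) implies (1) by Proposition \ref{backward}. The last assertion follows from Propositions \ref{forward} and \ref{backward}, since $X_\Lambda$ has degree $[\ZZ^2:\Lambda]$.
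\end{proof}

The next result is Theorem B.

\begin{theorem}\label{undecidable}
For triangulated compact, orientable, irreducible $3$-manifolds $X$ bounded by tori, there is no algorithm to decide whether $X$ has a finite cover that embeds in $S^3$, none to decide whether $X$ is finitely covered by the exterior of a link in $S^3$, and none to decide whether $X$ is universal. Among those $X$ having a finite cover that embeds in $S^3$, the least degree of such a cover is not bounded by any computable function of the number of tetrahedra.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, an algorithm for any one of the three problems would decide whether a set of Wang tiles admits a periodic tiling. This is impossible by \ref{tiles}.

Suppose that there were a computable bound as in the last sentence. Given $\calw$, we could then compute a number $d$ such that, if $\calw$ admits a periodic tiling, it admits one invariant under a subgroup of index at most $d$. There are only finitely many such subgroups $\Lambda$, and for each there are only finitely many maps $\ZZ^2/\Lambda\to\calw$ to examine. So we could again decide whether $\calw$ admits a periodic tiling.
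\end{proof}

\begin{para}\label{spines}
For the application to complexes we recall Casler's results \cite{casler}; see also \cite[Section 1.1]{matveev}. A {\it special polyhedron} is a compact $2$-dimensional polyhedron in which the link of each point is a circle, a theta graph, or the complete graph on four vertices, and whose intrinsic $1$- and $2$-dimensional strata are open cells. Every compact, connected $3$-manifold with non-empty boundary collapses to a special polyhedron, called a {\it special spine}, and one can be constructed from a triangulation. Two such manifolds having homeomorphic special spines are homeomorphic.
\end{para}

We conclude with Theorem C.

\begin{theorem}\label{complexes}
There is no algorithm to decide whether a finite, connected $2$-dimensional simplicial complex has a finite cover that embeds piecewise linearly in $\RR^3$.
\end{theorem}

\begin{proof}
Given $\calw$, construct $X$ as in Theorem \ref{main}, and let $P$ be a triangulated special spine of $X$. The finite covers of $P$ are precisely the preimages $P'$ of $P$ in the finite covers $X'$ of $X$, and $P'$ is a special spine of $X'$. If $X'$ embeds in $S^3$, then $P'$ embeds in $\RR^3$. Conversely, if $P'$ embeds in $\RR^3$, its regular neighborhood has $P'$ as a special spine, and so is homeomorphic to $X'$ by \ref{spines}. Hence $P$ has a finite cover that embeds in $\RR^3$ if and only if $\calw$ admits a periodic tiling. The conclusion now follows from \ref{tiles}.
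\end{proof}

\begin{thebibliography}{99}

\bibitem{alexander} J. W. Alexander, On the subdivision of $3$-space by a polyhedron, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 10} (1924), 6--8.

\bibitem{afw} M. Aschenbrenner, S. Friedl and H. Wilton, Decision problems for $3$-manifolds and their fundamental groups, {\it Geom. Topol. Monogr.} {\bf 19} (2015), 201--236.

\bibitem{berger} R. Berger, The undecidability of the domino problem, {\it Mem. Amer. Math. Soc.} {\bf 66} (1966).

\bibitem{bw} M. R. Bridson and H. Wilton, The triviality problem for profinite completions, {\it Invent. Math.} {\bf 202} (2015), 839--874.

\bibitem{casler} B. G. Casler, An imbedding theorem for connected $3$-manifolds with boundary, {\it Proc. Amer. Math. Soc.} {\bf 16} (1965), 559--566.

\bibitem{cot} T. D. Cochran, K. E. Orr and P. Teichner, Structure in the classical knot concordance group, {\it Comment. Math. Helv.} {\bf 79} (2004), 105--123.

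\bibitem{mrst} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer, Embeddability in $\RR^3$ is NP-hard, {\it J. ACM} {\bf 67} (2020), Art. 20.

\bibitem{fox} R. H. Fox, On the imbedding of polyhedra in $3$-space, {\it Ann. of Math.} {\bf 49} (1948), 462--470.

\bibitem{freedman} M. H. Freedman, $k$-SAT on groups and undecidability, in {\it Proceedings of the 30th ACM Symposium on Theory of Computing}, 1998, 572--576.

\bibitem{ggrr} F. Gonz\'alez-Acu\~na, A. Guzm\'an-Trist\'an, J. Rodr\'iguez-Viorato and J. A. Rodr\'iguez Migueles, On the existence of universal links in three-manifolds, arXiv:2511.14985.

\bibitem{gk} Yu. Sh. Gurevich and I. O. Koryakov, Remarks on Berger's paper on the domino problem, {\it Siberian Math. J.} {\bf 13} (1972), 319--321.

\bibitem{habiro} K. Habiro, Claspers and finite type invariants of links, {\it Geom. Topol.} {\bf 4} (2000), 1--83.

\bibitem{hempel} J. Hempel, {\it $3$-Manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

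\bibitem{hlm-borromean} H. M. Hilden, M. T. Lozano and J. M. Montesinos, The Whitehead link, the Borromean rings and the knot $9_{46}$ are universal, {\it Collect. Math.} {\bf 34} (1983), 19--28.

\bibitem{hlm-knots} H. M. Hilden, M. T. Lozano and J. M. Montesinos, On knots that are universal, {\it Topology} {\bf 24} (1985), 499--504.

\bibitem{hlm-nonsimple} H. M. Hilden, M. T. Lozano and J. M. Montesinos, Non-simple universal knots, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 102} (1987), 87--95.

\bibitem{hlm-orbifolds} H. M. Hilden, M. T. Lozano and J. M. Montesinos-Amilibia, On universal hyperbolic orbifold structures in $S^3$ with the Borromean rings as singularity, {\it Hiroshima Math. J.} {\bf 40} (2010), 357--370.

\bibitem{hlineny} P. Hlin\v en\'y, 20 years of Negami's planar cover conjecture, {\it Graphs Combin.} {\bf 26} (2010), 525--536.

\bibitem{mstw} J. Matou\v sek, E. Sedgwick, M. Tancer and U. Wagner, Embeddability in the $3$-sphere is decidable, {\it J. ACM} {\bf 65} (2018), Art. 5.

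\bibitem{matveev} S. Matveev, {\it Algorithmic Topology and Classification of $3$-Manifolds}, 2nd ed., Springer, 2007.

\bibitem{reid} A. W. Reid, Arithmeticity of knot complements, {\it J. London Math. Soc.} (2) {\bf 43} (1991), 171--184.

\bibitem{riley} R. Riley, A quadratic parabolic group, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 77} (1975), 281--288.

\bibitem{serre} J.-P. Serre, {\it Trees}, Springer, 1980.

\bibitem{thurston} W. P. Thurston, Universal links, preprint, 1982.

\end{thebibliography}

\end{document}
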